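\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

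\title[Blowup for the focusing $\Phi^4_2$ and $\Phi^4_3$ models]{Almost sure blowup with a universal profile for the focusing dynamical $\Phi^4_2$ and $\Phi^4_3$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the renormalized focusing cubic heat equation with space-time white noise on the two- and three-dimensional torus. We prove that, for any initial data, the solution almost surely blows up in finite time, at the ODE rate, at exactly one point, and with the Herrero--Vel\'azquez profile. The proof removes the rough part of the solution before passing to similarity coordinates, and uses shifts of the noise to exclude all other singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the dynamical $\Phi^4_d$ model with the focusing sign,
\begin{equation}\label{spde}
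\begin{cases}
\partial_t\phi=\Delta\phi+\phi^3-\infty\cdot\phi+\xi \qquad (t,x)\in(0,\infty)\times\T^d,\\
\phi(0)=\phi_0 .
\end{cases}
\end{equation}
Here, $d\in\{2,3\}$ and $\xi$ is space-time white noise. The solution is a distribution at every positive time, and $\infty\cdot\phi$ stands for the counterterm in Definition \ref{def:solution}. The scaling $\phi\mapsto\lambda\phi(\lambda^2t,\lambda x)$ preserves the cubic heat equation and multiplies the noise, in law, by $\lambda^{2-d/2}$. The noise is therefore subcritical at small scales.

Local solutions were constructed by Da Prato and Debussche \cite{DPD} for $d=2$ and by Hairer \cite{Hairer} for $d=3$, see also \cite{CC,JP}. The local theory does not depend on the sign of the cubic term. With the defocusing sign, all solutions are global and come down from infinity \cite{GH,MoW,MW}. With the focusing sign, the Gibbs measure cannot be normalized already for $d=2$ \cite{BS,OST}, and the local theory ends with a blowup alternative. This leaves open whether the solution does blow up and, if so, what the singularity looks like. We answer both questions.

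Let us first recall what is known for the deterministic equation $\partial_tu=\Delta u+u^3$ in dimensions $d\le3$. Every blowup is of type I, that is, $\|u(t)\|_\infty\lesssim(T-t)^{-1/2}$ \cite{GK87,GMS}. Near a blowup point, the solution resembles the ODE-blowup
\[
\pm\kappa(T-t)^{-\frac12},\qquad\text{where }\kappa:=2^{-\frac12},
\]
see \cite{GK89}. The possible corrections were classified in \cite{FK,FL,HV93,V93}, and there are infinitely many of them. The simplest one leads to the profile
\begin{equation}\label{profile}
(T-t)^{-\frac12}\Big(2+\frac{|x-a|^2}{3(T-t)|\log(T-t)|}\Big)^{-\frac12},
\end{equation}
which occurs and is stable \cite{BK,MZ97}. Herrero and Vel\'azquez \cite{HV92} proved that it is generic for nonnegative solutions in one dimension. Their higher-dimensional version was not published, see the discussion in \cite{MZ26}. Flatter profiles, cross-shaped profiles, and several blowup points are also possible \cite{BK,MZ26}. The rate and the classification persist under lower-order perturbations which are functions of $u$ \cite{Nguyen}.

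For stochastic heat equations with function-valued solutions, there are sharp criteria for the occurrence of blowup \cite{BG,DKZ,JO,Mueller}. Almost sure blowup for a quadratic stochastic wave equation was recently shown in \cite{LLLOT} by the test function method. These arguments use convexity or positivity of the nonlinearity, or a mean value of the solution, and they do not describe the singularity. The renormalized cube is neither convex nor of one sign. We are not aware of an earlier proof of almost sure blowup for \eqref{spde}, or of an earlier determination of the blowup rate for a renormalized parabolic equation.

Our starting point comes from dispersive equations. Bringmann \cite{Bringmann} proved that the ODE-blowup of the quintic wave equation is stable under small random perturbations below the energy space; see \cite{FM} for a related result on the Schr\"odinger equation. His observation is that one should apply the Bourgain--Da Prato--Debussche trick \cite{Bourgain,DPD} to the \emph{free} evolution first and introduce similarity coordinates afterwards. The rough terms then decay in similarity time, and the deterministic theory can be used as it stands. We apply this idea to \eqref{spde}. In our setting neither the noise nor the distance to a given blowup solution is small, so the idea has to be combined with two non-perturbative arguments. They are described after the main theorem.

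\begin{definition}[Renormalized solution]\label{def:solution}
Let $\xi$ be white noise on $\R\times\T^d$ and let $\xi_N$ be its spatial mollification at scale $N^{-1}$. Set $\cI F(t):=\int_{-\infty}^te^{(t-t')(\Delta-1)}F(t')\dd t'$, $X:=\cI\xi$, $X_N:=\cI\xi_N$, and $c_N:=\E X_N^2$. Set $c_N':=0$ if $d=2$ and $c_N':=\E[(X_N^2-c_N)\,\cI(X_N^2-c_N)]$ if $d=3$. Fix $\fm\in\R$. The solution $\phi$ of \eqref{spde} is the limit in probability of the solutions of
\begin{equation}\label{regularized}
\partial_t\phi_N=\Delta\phi_N+\phi_N^3-(3c_N+9c_N'+\fm)\phi_N+\xi_N,\qquad\phi_N(0)=\phi_0 .
\end{equation}
We denote by $T\in(0,\infty]$ its maximal time of existence in the H\"older space $\cC^{-3/5}$.
\end{definition}

The construction is recalled in Section \ref{sec:dpd}. It shows that $\phi-X$ is a continuous function on $(0,T)\times\T^d$.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, let $\fm\in\R$, and let $\phi_0\in\cC^{-\alpha}(\T^d)$ for some $\alpha<3/5$. Then, almost surely, $T<\infty$ and there exist a point $a\in\T^d$ and a sign $\iota\in\{\pm1\}$ with the following properties.
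\begin{enumerate}
\item[(i)] For every neighborhood $\Omega$ of $a$, the function $\phi-X$ is bounded on $[T/2,T)\times(\T^d\setminus\Omega)$.
\item[(ii)] It holds that
\[
\lim_{t\uparrow T}\ \sup_{x\in\T^d}\bigg|(T-t)^{\frac12}(\phi-X)(t,x)-\iota\Big(2+\frac{\dist(x,a)^2}{3(T-t)|\log(T-t)|}\Big)^{-\frac12}\bigg|=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In particular, $\|(\phi-X)(t)\|_\infty\sim\kappa(T-t)^{-1/2}$. Under the rescaling in (ii), the process $X$ tends to zero in $\cC^{-3/5}$. Thus, $\phi$ itself has the profile \eqref{profile} in the sense of distributions. The profile does not depend on $\phi_0$, on $\fm$, or on the realization of the noise.
\end{remark}

\begin{remark}
The conclusion holds for each fixed $\phi_0$, including those for which the deterministic solution is global or has a degenerate singularity. We only treat the torus and the first blowup time.
\end{remark}

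We now describe the two additional arguments and the plan of the paper. Section \ref{sec:prelim} collects background material. In Section \ref{sec:reform}, we remove the rough part of $\phi$ and show that the remainder solves the deterministic equation in similarity coordinates up to exponentially small errors, provided that it obeys a type I bound.

In Section \ref{sec:prob}, we prove that $T<\infty$ and that the type I bound holds almost surely. The energy method of \cite{GK87,GMS} is not available. Instead, we add a constant $\lambda$ to the noise and show that, after a change of unknown, the solution satisfies $\partial_\lambda U\gtrsim|U|^3$. The auxiliary function in this step is modeled on that of Friedman and McLeod \cite{FMc}. That type II blowup is exceptional in ordered families was observed for radial supercritical equations by Matano and Merle \cite{MM}.

In Section \ref{sec:nonlinear}, we classify the type I singularities, following the deterministic theory. We then show that several blowup points, or a degenerate one, occur with probability zero. The idea of removing degenerate singularities by exciting unstable modes goes back to \cite{HV92}, and it was developed for mean curvature flow in \cite{SX,Sz}. We need a null set instead of a dense set, and we obtain it from a Jacobian estimate and a covering argument in the spirit of \cite{FRS}. No genericity result is used.

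\section{Notation and preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the bounds fixed in the statement at hand. We set $\langle y\rangle:=(1+|y|^2)^{1/2}$ and view functions on $\T^d$ as periodic functions on $\R^d$.

\subsection{H\"older spaces}
Let $\cC^\alpha:=B^\alpha_{\infty,\infty}(\R^d)$. For $0<\alpha<\theta$ and $0<\lambda,t\le1$, we have the standard estimates \cite{BCD}
\begin{gather}
\|fg\|_{\cC^{-\alpha}}\lesssim\|f\|_{\cC^{-\alpha}}\|g\|_{\cC^\theta},\qquad
\|fg\|_{\cC^\theta}\lesssim\|f\|_\infty\|g\|_{\cC^\theta}+\|f\|_{\cC^\theta}\|g\|_\infty,\label{product}\\
\|f(\lambda\,\cdot)\|_{\cC^{-\alpha}}\lesssim\lambda^{-\alpha}\|f\|_{\cC^{-\alpha}},\label{scaling}\\
\|e^{t\Delta}f\|_\infty+t^{\frac\theta2}\|e^{t\Delta}f\|_{\cC^\theta}\lesssim\min\big(\|f\|_\infty,\ t^{-\frac\alpha2}\|f\|_{\cC^{-\alpha}}\big).\label{heat}
\end{gather}
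The estimate \eqref{heat} also holds for $\langle x\rangle^{-m}e^{t\Delta}\langle x\rangle^m$, for any fixed $m\ge0$. We write
\[
\|f\|_{[m]}:=\sup_y\,\langle y\rangle^{-m}|f(y)|.
\]

\subsection{Gaussian spaces}
Let $\rho(y):=(4\pi)^{-d/2}e^{-|y|^2/4}$. For $r<\infty$, we denote the norm of $L^r(\rho\dd y)$ by $\|\cdot\|_r$. By Cauchy--Schwarz,
\begin{equation}\label{affine}
\|f(\theta\,\cdot+\,y_0)\|_r\lesssim\|f\|_{2r}\qquad\text{if }|y_0|\le1\text{ and $\theta$ is close to $1$.}
\end{equation}
The operators
\[
\cA:=\Delta-\tfrac12y\cdot\nabla\qquad\text{and}\qquad\cL:=\cA+1
\]
are self-adjoint on $L^2(\rho\dd y)$. The eigenvalues of $\cL$ are $1-j/2$, $j\ge0$, with Hermite polynomials as eigenfunctions. We let $P$ be the orthogonal projection onto the unstable modes, which have the orthonormal basis $1,y_1/\sqrt2,\dots,y_d/\sqrt2$. The kernel of $\cL$ consists of the polynomials $p_A(y):=y\cdot Ay-2\tr A$ with $A$ symmetric. By Wick's formula, the projection of $p_A^2$ onto the kernel is $8p_{A^2}$. For a function $V$, we have
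\begin{equation}\label{trace}
\tr(PVP)=\int V\,\big(1+\tfrac12|y|^2\big)\rho\dd y,\qquad\text{and in particular}\qquad\tr(Pp_AP)=4\tr A .
\end{equation}
We use Mehler's formula for $e^{s\cA}$ and Nelson's estimate $\|e^{2\cA}f\|_8\le\|f\|_2$ \cite{Nelson}. The one deep deterministic input is the following Liouville theorem.

\begin{theorem}[Merle--Zaag \cite{MZ00}]\label{liouville}
Let $d\le3$ and let $w$ be a bounded solution of $\partial_sw=\cA w-\frac12w+w^3$ on $\R^d\times\R$. Then $w$ equals $0$, $\pm\kappa$, or $\pm\kappa(1+e^{s-s_*})^{-1/2}$ for some $s_*\in\R$.
\end{theorem}

\subsection{Probability theory}
Let $g\in L^2(\R\times\T^d)$ be deterministic. By the Cameron--Martin theorem, the laws of $\xi$ and $\xi+g$ are equivalent. By Cauchy--Schwarz, every measurable set $S$ satisfies
\begin{equation}\label{CM}
\PP(\xi+g\in S)\le e^{\|g\|_{L^2}^2/2}\,\PP(\xi\in S)^{\frac12}.
\end{equation}

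We call $1_I(t)\eta(x)$ an \emph{elementary forcing} if $I\subset(0,\infty)$ is a compact interval with rational endpoints and $\eta$ is a real trigonometric polynomial with rational coefficients. Let $(\psi_j)_{j\ge1}$ enumerate them, and let $\cG$ be their closed span in $L^2\cap L^\infty$. Choose $\gamma_j>0$ with $\sum_j\gamma_j\|\psi_j\|_{\cG}<\infty$. Let $\nu$ be the law of $\sum_j\gamma_j\lambda_j\psi_j$, where the $\lambda_j$ are independent and uniform on $[-1,1]$. The phrase \emph{almost every $g$} refers to $\nu$. This is a version of prevalence \cite{HSY}. Fubini's theorem gives the following criterion.

\begin{lemma}[Null slices]\label{slices}
Let $\Gamma\subset\cG$ be a Borel set and let $j_1,\dots,j_n$ be distinct. Assume that $\{\lambda\in\R^n\colon g+\sum_i\lambda_i\psi_{j_i}\in\Gamma\}$ is Lebesgue null for every $g\in\cG$. Then $\nu(\Gamma)=0$.
\end{lemma}

\section{The Da Prato--Debussche trick and similarity coordinates}\label{sec:reform}

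\subsection{The Da Prato--Debussche trick}\label{sec:dpd}
We reduce \eqref{spde}, with an additional forcing $g\in\cG$, to
\begin{equation}\label{veq}
\partial_tv=\Delta v+B\cdot\nabla v+h^2v^3+Z_2v^2+Z_1v+Z_0+h^{-1}g .
\end{equation}
The \emph{size} of the coefficients on a time interval $J$ is
\[
\sup_{t\in J}\Big(\|B(t)\|_{\cC^{-1/10}}+\sum_{k=0}^2\|Z_k(t)\|_{\cC^{-3/5}}+\|h^{-1}(t)\|_\infty\Big)+\|h\|_{C^{2/5}(J\times\T^d)} .
\]
We call the coefficients \emph{admissible} if $h>0$ and if, on each compact interval, they are limits of smooth coefficients in these norms.

For admissible coefficients and $v(0)\in\cC^{-3/5}$, the estimates \eqref{product} and \eqref{heat} give a local solution by contraction in the norm $\sup_t(t^{3/10}\|v(t)\|_\infty+t^{9/10}\|v(t)\|_{\cC^{6/5}})$. We denote its maximal time by $T=T(g)$. If $T<\infty$, then $\|v(t)\|_{\cC^{-3/5}}$, and hence $\|v(t)\|_\infty$, tends to infinity as $t\uparrow T$. On compact subintervals of $(0,T)$, the solution depends smoothly on $g$ and is stable under mollification of the coefficients, the data, and $g$.

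\begin{proposition}[\cite{DPD,JP}]\label{transform}
There are stationary processes $R_N,h_N,B_N,Z_{k,N}$ with the following properties. The function $\phi_N$ solves \eqref{regularized} with an additional forcing $g$ if and only if $v=h_N^{-1}(\phi_N-R_N)$ solves \eqref{veq} with these coefficients. The coefficients converge in probability to admissible ones. Furthermore, $h_N^{\pm1}\to h^{\pm1}$ in $C_t\cC^{9/10}$ and $R_N\to R$ in $C_t\cC^{-3/5}$, and $R-X$ is a continuous function.
\end{proposition}

\begin{proof}
We omit the index $N$ and write $X^{(2)}:=X^2-c$ and $X^{(3)}:=X^3-3cX$. For $d=2$, we take
\[
R=X,\quad h=1,\quad B=0,\quad Z_2=3X,\quad Z_1=3X^{(2)}-\fm,\quad Z_0=X^{(3)}+(1-\fm)X,
\]
as in \cite{DPD}. For $d=3$, this is the transformation of Jagannath and Perkowski \cite{JP}. Since they work with the defocusing sign, we record the computation for ours. Let $Y:=\cI X^{(3)}$ and $H:=\cI X^{(2)}$, and let $\prec$ and $\circ$ be the paraproduct and the resonant product. By \cite{CC,JP,MWX}, the processes
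\[
X,\quad X^{(2)},\quad Y,\quad H,\quad Y\circ X,\quad H\circ X^{(2)}-c',\quad|\nabla H|^2-c',\quad Y\circ X^{(2)}-3c'X
\]
converge in $C_t\cC^{\alpha-}$ for $\alpha=-\frac12,-1,\frac12,1,0,0,0,-\frac12$, respectively. In addition, $Y$ converges in $C^{1/8}_tL^\infty$ and $H$ in $C_t^{1/2-}L^\infty$. With $h:=e^{3H}$ and $\phi=X+Y+h\tilde v$, the equation becomes
\begin{align*}
(\partial_t-\Delta+1)\tilde v={}&6\nabla H\cdot\nabla\tilde v+\big(9(|\nabla H|^2-c')+3H\big)\tilde v+S\\
&+h^{-1}\big(3X(Y+h\tilde v)^2+(Y+h\tilde v)^3+(1-\fm)(X+Y+h\tilde v)+g\big),
\end{align*}
where $S:=3h^{-1}(X^{(2)}Y-3c'X-3c'Y)$. We write $\approx$ for equality up to terms which converge in $C_t\cC^{-1/2-}$, and set $f:=3h^{-1}Y$. Paralinearization and the commutator lemma of \cite{GIP} give $XY\approx XY^2\approx0$ and
\[
S\approx3h^{-1}(Y\prec X^{(2)})-3c'f\approx f\prec X^{(2)}+3Y(h^{-1}\circ X^{(2)})-3c'f\approx f\prec X^{(2)}-6c'f .
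\]
Let $Q$ be defined as $\cI(f\prec X^{(2)})$, but with the kernel smoothly truncated to $t-t'\le1$. Then $Q$ is stationary and $(\partial_t-\Delta+1)Q\approx f\prec X^{(2)}$. The commutator estimate for the heat semigroup and the paraproduct \cite{CC} shows that $Q-f\prec H$ converges in $C_t\cC^{5/4-}$. Hence, $6\nabla H\cdot\nabla Q\approx6c'f$, which cancels the divergent part of $S$. Since $h$ and $Q$ converge in $C_t\cC^{1-}$, the function $v:=\tilde v-Q$ solves \eqref{veq} with $B=6\nabla H$ and $Z_k\approx0$. Finally, $R=X+Y+hQ$.
\end{proof}

Let $v$ solve \eqref{veq} with the limiting coefficients and $v(0)=h(0)^{-1}(\phi_0-R(0))$. We set
\[
u:=hv\qquad\text{and}\qquad\phi^g:=R+u .
\]
The solution in Definition \ref{def:solution} is $\phi=\phi^0$. For each deterministic $g\in\cG$, we have almost surely that
\begin{equation}\label{shift}
\phi^g\text{ is the solution of \eqref{spde} with noise }\xi+g,\text{ and its maximal time is }T(g).
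\end{equation}
Indeed, both objects are limits of the same regularized solutions. They therefore agree as long as both exist, and each ceases to exist only when its $\cC^{-3/5}$-norm diverges.

\subsection{Similarity coordinates}
For a \emph{frame} $(b,T')\in\T^d\times(0,\infty)$, we set
\[
w_{b,T'}(y,s):=e^{-\frac s2}\,u\big(T'-e^{-s},\,b+e^{-\frac s2}y\big),\qquad y\in\R^d .
\]
We say that $\partial_sz=\cL z+F$ holds on $[s,s+1]$ \emph{with error $\delta$} if
\[
\sup_{0\le r\le1}\Big\|z(s+r)-e^{r\cL}z(s)-\int_0^re^{(r-r')\cL}F(s+r')\dd r'\Big\|_{[m]}\le\delta .
\]
Replacing $(\cL,F)$ by $(\cL-c,F+cz)$ changes the error by at most a constant factor.

\begin{lemma}[Decay of the rough terms]\label{decay}
Let $K\ge1$, $m\ge0$, and $s\ge0$. Let $w=w_{b,T'}$ satisfy $|w|\le K$ on $\R^d\times[s,s+1]$. Assume that the size of the coefficients and $\|g\|_\infty$ are at most $K$ on the corresponding time interval. Then, on $[s,s+1]$,
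\begin{equation}\label{approxN}
\partial_sw=\cL w+(w^2-\tfrac32)w\qquad\text{with error }\lesssim e^{-\frac s5}\|w(s)\|_{[m]}+e^{-\frac{6s}5}.
\end{equation}
Let $w'$ be a second such solution, with the same coefficients and the same forcing on this interval. Then $z=w-w'$ and $V=w^2+ww'+w'^2-\frac32$ satisfy
\begin{equation}\label{approxL}
\partial_sz=\cL z+Vz\qquad\text{with error }\lesssim e^{-\frac s5}\|z(s)\|_{[m]} .
\end{equation}
The same holds with $V=3w^2-\frac32$ if $z$ is the derivative of $w$ along a forcing which vanishes on this interval.
\end{lemma}

\begin{proof}
Let $\lambda:=e^{-s/2}$ and replace $v$ by $\lambda v(T'-\lambda^2+\lambda^2t,b+\lambda x)$, where $0\le t\le1-e^{-1}$. By \eqref{scaling}, the new coefficients $B,Z_1,Z_2$ have size $O(\lambda^{2/5})$, and $Z_0+h^{-1}g$ has size $O(\lambda^{12/5})$. Since $|v|\lesssim1$, \eqref{product} bounds all terms other than $\Delta v$ in $\cC^{-3/5}$ by $C(1+\|v\|_{\cC^{6/5}})$. By \eqref{heat} and the singular Gronwall inequality, $\|v(t)\|_{\cC^{6/5}}\lesssim t^{-3/5}$.

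Next, let $\zeta:=\langle x\rangle^{-m}v$ and $n(t):=\|\zeta(t)\|_\infty+t^{3/5}\|\zeta(t)\|_{\cC^{6/5}}$. By \eqref{product},
\[
\big\|\langle x\rangle^{-m}\big(B\cdot\nabla v+Z_2v^2+Z_1v+Z_0+h^{-1}g\big)\big\|_{\cC^{-3/5}}\lesssim\lambda^{\frac25}t^{-\frac35}n(t)+\lambda^{\frac{12}5},
\]
and $\|\langle x\rangle^{-m}h^2v^3\|_\infty\lesssim n(t)$. The weighted version of \eqref{heat} and Gronwall's inequality give $n(t)\lesssim\|v(0)\|_{[m]}+\lambda^{12/5}$. Using \eqref{heat} once more,
\[
v(t)=e^{t\Delta}v(0)+\int_0^te^{(t-t')\Delta}(h^2v^3)(t')\dd t'+E(t),\qquad\|E(t)\|_{[m]}\lesssim\lambda^{\frac25}\|v(0)\|_{[m]}+\lambda^{\frac{12}5}.
\]
We multiply this identity by $h(t,x)$. In the rescaled variables, $h(t,x)/h(t',x')=1+O(\lambda^{2/5}\langle x-x'\rangle)$. Hence, $u=hv$ satisfies the Duhamel formula for $\partial_tu=\Delta u+u^3$ with an error of the same size. In similarity coordinates, this is \eqref{approxN}.

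The difference $v-v'$ solves a linear equation with the rough potential $Z_2(v+v')+Z_1$ and without a source term. The same estimates with $\zeta=\langle x\rangle^{-m}(v-v')$ yield \eqref{approxL}. The linearized equation is the case $v'=v$.
\end{proof}

\subsection{The linearized problem}
The potential $V$ will be small in Gaussian norms but only bounded at infinity. As in \cite{BK}, we control large $y$ with a polynomial weight.

\begin{lemma}[One time step]\label{step}
For every $K\ge1$ there are $m\ge2$ and $C\ge1$ with the following property. Let $z$ be bounded and satisfy $\partial_sz=\cL z+Vz$ on $[s,s+1]$ with error $\delta$. Assume that $|V|\le K$ and $\|V\|_4\le\omega\le K$ on this interval. Then, for $0\le r\le1$,
\begin{align}
\|z(s+r)\|_{[m]}&\le C\|z(s)\|_{[m]}+C\delta,\label{step1}\\
\|z(s+1)\|_{[m]}&\le\tfrac14\|z(s)\|_{[m]}+C\|z(s)\|_2+C\delta,\label{step2}\\
\|z(s+r)-e^{r\cL}z(s)\|_2&\le C\omega\|z(s)\|_{[m]}+C\delta .\label{step3}
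\end{align}
\end{lemma}

\begin{proof}
Iterating the Duhamel formula and using that $e^{r\cA}$ is positive, we obtain
\[
|z(s+r)|\le e^{(K+1)r}e^{r\cA}|z(s)|+C\delta\langle y\rangle^m .
\]
This gives \eqref{step1}. By Mehler's formula, $e^{\cA}\langle y\rangle^m\le2e^{-m/2}\langle y\rangle^m$ outside a ball whose radius depends on $m$. Inside this ball, $e^{\cA}|z(s)|\lesssim\|z(s)\|_2$. Thus, \eqref{step2} holds once $2e^{K+1-m/2}\le1/4$. Finally, \eqref{step3} follows from $\|Vz\|_2\lesssim\|V\|_4\|z\|_{[m]}$ and \eqref{step1}.
\end{proof}

\subsection{The order of the transformations}
The order taken from \cite{Bringmann} matters for a second reason here. The blowup time and point depend on the future of the noise. If one passed to similarity coordinates first, the stochastic integrals and their renormalization would have to be defined in an anticipating frame. In the present order, all stochastic objects are built once in Cartesian coordinates. Lemma \ref{decay} then holds pathwise and in all frames simultaneously.

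\section{Probabilistic bounds on the blowup time and rate}\label{sec:prob}

\begin{proposition}\label{rate}
\begin{enumerate}
\item[(i)] The solution of \eqref{spde} satisfies $T<\infty$ almost surely.
\item[(ii)] Fix admissible coefficients and $v(0)\in\cC^{-3/5}$. For almost every $g$, either $T(g)=\infty$ or
\begin{equation}\label{typeI}
\limsup_{t\uparrow T}\,(T-t)^{\frac12}\|v(t)\|_\infty<\infty .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{remark}
We do not claim \eqref{typeI} for every $g$. The proof uses the maximum principle, so we first trade the rough terms in \eqref{veq} for pointwise bounded ones. The change of unknown is of Doss--Sussmann type. As in \cite{GH,MoW}, it acts at a length scale determined by the amplitude of the solution.
\end{remark}

Let $\cD:=\partial_t-\Delta-B\cdot\nabla$ and $J:=[t_0,t_0+1]$, where $t_0>0$.

\begin{lemma}[Change of unknown]\label{corrector}
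Let the coefficients be smooth and of size at most $K$ on $J$. Let $M_0$ be sufficiently large depending on $K$, and set $\mu(r):=(M_0^2+r^2)^{1/2}$. There is a family of increasing diffeomorphisms $\Phi(t,x,\cdot)$ of $\R$ with $\Phi(t_0,x,r)=r$ and $|\Phi-r|\le\mu/2$ such that $v=\Phi(t,x,U)$ transforms \eqref{veq} into
\begin{equation}\label{Ueq}
\cD U=h^2U^3+G_0+G_1\cdot\nabla U+G_2|\nabla U|^2+G_3\,g,\qquad G_j=G_j(t,x,U).
\end{equation}
For $k=0,1$, we have
\begin{equation}\label{Gbounds}
|\partial_r^kG_0|\lesssim\mu^{\frac{13}5-k},\quad|\partial_r^kG_1|\lesssim\mu^{\frac35-k},\quad|\partial_r^kG_2|\lesssim\mu^{-\frac75-k},\quad G_3\sim1,\quad|\partial_rG_3|\lesssim1 .
\end{equation}
The implicit constants depend only on $K$.
\end{lemma}

\begin{proof}
We set $\Phi:=r+\Theta$, where, for each fixed $r$,
\[
(\cD+M_0^2+r^2)\Theta=Z_2(r+\Theta)^2+Z_1(r+\Theta)+Z_0,\qquad\Theta(t_0)=0 .
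\]
Fix $r_0\in\R$, let $\mu=\mu(r_0)$, and let $r\in\mathbb C$ satisfy $|r-r_0|\le c\mu$ for a small absolute $c>0$. Write $\Theta=\mu\tilde\Theta(\mu^2(t-t_0),\mu x)$. Then
\[
(\partial_t-\Delta+1)\tilde\Theta=\Big(1-\frac{M_0^2+r^2}{\mu^2}\Big)\tilde\Theta+\tilde B\cdot\nabla\tilde\Theta+\sum_{k=0}^2\tilde Z_k\Big(\frac r\mu+\tilde\Theta\Big)^k .
\]
The first coefficient is $O(c)$. By \eqref{scaling}, $\tilde B$ and $\tilde Z_k$ have size $O(\mu^{-2/5})$. By \eqref{heat}, the inverse of $\partial_t-\Delta+1$ maps $L^\infty_t\cC^{-3/5}$ into $L_t^\infty\cC^{6/5}$, uniformly in the length of the time interval. For large $M_0$, a contraction argument yields a solution which is holomorphic in $r$ and satisfies $\|\tilde\Theta\|_{L^\infty_t\cC^{6/5}}\lesssim\mu^{-2/5}$. By uniqueness, it does not depend on $r_0$. Cauchy's estimates give, for real $r$ and $0\le k\le3$,
\[
|\partial_r^k\Theta|+\mu^{-1}|\nabla\partial_r^k\Theta|\lesssim\mu^{\frac35-k}.
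\]
In particular, $|\Theta|\le\mu/2$ and $|\partial_r\Theta|\le1/2$. By the chain rule, the terms $Z_k\Phi^k$ cancel and
\[
\partial_r\Phi\;\cD U=h^2\Phi^3+\mu^2\Theta+2\nabla\partial_r\Theta\cdot\nabla U+\partial_r^2\Theta\,|\nabla U|^2+h^{-1}g .
\]
Dividing by $\partial_r\Phi$ gives \eqref{Ueq} and \eqref{Gbounds}.
\end{proof}

\begin{lemma}[Constant shifts]\label{shifts}
Let the coefficients be admissible and of size at most $K$ on $J$, let $\|g\|_\infty\le K$, and assume that $T(g)>t_0$. Let $v^\lambda$ be the solution with forcing $g+\lambda1_J$.
\begin{enumerate}
\item[(i)] Let $-1\le\lambda_1<\lambda_2\le1$ and $t\in(t_0,t_0+1]$. If $v^{\lambda_1}$ and $v^{\lambda_2}$ exist up to and including time $t$, then so does $v^\lambda$ for all $\lambda\in[\lambda_1,\lambda_2]$, and
\[
\max_xv^{\lambda_1}(t,x),\ \ -\min_xv^{\lambda_2}(t,x)\ \le\ C(K)\,(t-t_0)^{-\frac32}(\lambda_2-\lambda_1)^{-\frac12}.
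\]
\item[(ii)] For every $L$ there is $M=M(K,L)$ such that $v(t_0)\ge-L$ implies $T(g+M1_J)\le t_0+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants depend only on $K$ and $L$. By stability under mollification, we may assume that the coefficients, $g$, and $v(t_0)$ are smooth on $J$. We translate time so that $t_0=0$.

(i) The comparison principle gives $v^{\lambda_1}\le v^\lambda\le v^{\lambda_2}$, so $v^\lambda$ exists up to time $t$. Let $U=U^\lambda$ be as in Lemma \ref{corrector}. We absorb $G_3(g+\lambda)$ into $G_0$, which preserves \eqref{Gbounds}. Then $z:=\partial_\lambda U$ satisfies $z(0)=0$ and $\cM z=G_3\gtrsim1$, where
\[
\cM:=\cD-(G_1+2G_2\nabla U)\cdot\nabla-\big(3h^2U^2+\partial_rG_0+\partial_rG_1\cdot\nabla U+\partial_rG_2|\nabla U|^2\big).
\]
Let $f(r):=\mu(r)^3+\mu(r)^{14/5}$. It satisfies
\[
f\lesssim\mu^3,\qquad|f'|\lesssim\mu^2,\qquad f''\ge3\mu,\qquad3r^2f-r^3f'\ge\tfrac15r^2\mu^{\frac{14}5}.
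\]
A direct computation and \eqref{Gbounds} yield
\begin{align*}
\cM f(U)={}&-h^2(3U^2f-U^3f')-f''|\nabla U|^2+f'G_0-f\partial_rG_0\\
&-f\partial_rG_1\cdot\nabla U-(f'G_2+f\partial_rG_2)|\nabla U|^2\\
\le{}&-cU^2\mu^{\frac{14}5}-3\mu|\nabla U|^2+C\mu^{\frac{23}5}+C\mu^{\frac{13}5}|\nabla U|+C\mu^{\frac35}|\nabla U|^2 ,
\end{align*}
with $c,C$ independent of $M_0$. We fix $M_0$ so large that $C\mu^{3/5}\le\mu$. Since $C\mu^{13/5}|\nabla U|\le\mu|\nabla U|^2+C'\mu^{21/5}$, we obtain $\cM f(U)\le-c\mu^{24/5}+C$, with new constants. For $t\le1$, we have $t^2\mu^3\le(t^3\mu^{24/5})^{5/8}$. Young's inequality therefore gives $\cM(t^3f(U))\le C$. For small $\varepsilon=\varepsilon(K)$, the maximum principle applied to $z-\varepsilon t^3f(U)$ shows that
\begin{equation}\label{FM}
\partial_\lambda U\ge\varepsilon t^3|U|^3 .
\end{equation}
We integrate \eqref{FM} in $\lambda$ at fixed $(t,x)$. Since $U$ is finite on $[\lambda_1,\lambda_2]$, both $U^{\lambda_1}$ and $-U^{\lambda_2}$ are at most $(2\varepsilon t^3(\lambda_2-\lambda_1))^{-1/2}$. The claim follows from $|\Phi-r|\le\mu/2$.

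(ii) The gradient terms in \eqref{Ueq} vanish at a spatial minimum. Hence, $y(t):=\min_xU(t,x)$ satisfies $y(0)\ge-L$ and
\[
y'\ge c\max(y,0)^3-C\max(-y,0)^3-C+cM\qquad\text{almost everywhere.}
\]
For large $M$, it follows that $y$ increases and $y'\ge c\max(y,0)^3+cM/2$. Increasing $M$ further, $y$ becomes infinite before time $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rate}]
(i) Let $S_n$ be the event that the coefficients have size at most $K$ on $[n,n+2]$. Let
\[
g_1:=-1_{[n,n+1]}\qquad\text{and}\qquad g_2:=M1_{[n+1,n+2]},
\]
where $M=M(K,C(K))$ is as in Lemma \ref{shifts}. On $S_n\cap\{T(0)=\infty\}$, both $T(g_1)$ and $T(g_2)$ exceed $n$. If $T(g_1)>n+1$, then Lemma \ref{shifts}(i) with $(\lambda_1,\lambda_2)=(-1,0)$ shows that the unforced solution satisfies $v(n+1)\ge-C(K)$. By Lemma \ref{shifts}(ii), this implies $T(g_2)\le n+2$. Using \eqref{shift} and \eqref{CM}, we obtain
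\[
\PP(S_n\cap\{T=\infty\})\le\sum_{i=1,2}\PP\big(n<T(g_i)\le n+2\big)\lesssim_K\PP(n<T\le n+2)^{\frac12}.
\]
The right-hand side tends to zero as $n\to\infty$. By stationarity, $\PP(T=\infty)\le\PP(S_1^c)$, which tends to zero as $K\to\infty$.

(ii) For rational $t_0>0$, let $\Gamma$ be the Borel set of all $g$ such that $T(g)\in(t_0,t_0+1)$ and \eqref{typeI} fails. It suffices to show that $\nu(\Gamma)=0$. We apply Lemma \ref{slices} with the single direction $1_J$. Since $g$ is arbitrary, we may restrict to $|\lambda|<1$, and we may assume that $T(g)>t_0$. By Lemma \ref{shifts}(i), the superlevel sets of
\[
\tau(\lambda):=\min\big(T(g+\lambda1_J),\,t_0+1\big)
\]
are intervals. Thus, $\tau$ is piecewise monotone and differentiable almost everywhere. Let $\lambda$ be a point of differentiability with $T=\tau(\lambda)\in(t_0,t_0+1)$, and let $L:=1+|\tau'(\lambda)|$. For $t$ close to $T$, the solutions with parameters $\lambda\pm(T-t)/(2L)$ exist beyond time $t$. Two applications of Lemma \ref{shifts}(i) give $\|v^\lambda(t)\|_\infty\lesssim(T-t)^{-1/2}$. Hence, $g+\lambda1_J\notin\Gamma$.
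\end{proof}

\section{The nonlinear problem}\label{sec:nonlinear}

Until Section \ref{sec:proof}, we fix admissible coefficients and $v(0)$. In Sections \ref{sec:points}--\ref{sec:profile}, we also fix $g$ such that $T<\infty$ and \eqref{typeI} holds, and we write $w_x:=w_{x,T}$. These three subsections adapt the deterministic arguments of \cite{FK,FL,GK89,MZ00,MZ26,V93}.

\subsection{Blowup points}\label{sec:points}
We call $a$ a \emph{blowup point} if $u$ is unbounded in every neighborhood of $(T,a)$. Since $\T^d$ is compact, there is at least one.

We first turn \eqref{approxN} into a differential equation. Let $\chi\in C_c^\infty((0,1))$ have integral one. For $w=w_x$, we set
\[
D(s,\sigma):=e^{(s-\sigma)\cL}w(\sigma)+\int_\sigma^se^{(s-\sigma')\cL}\big(w^3-\tfrac32w\big)(\sigma')\dd\sigma',\qquad\tilde w(s):=\int\chi(s-\sigma)D(s,\sigma)\dd\sigma .
\]
Lemma \ref{decay} with $m=0$ gives $D(s,\sigma)=w(s)+O(e^{-s/5})$ for $0\le s-\sigma\le1$. Since $\int\chi'=0$, it follows that
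\begin{equation}\label{tilde}
\tilde w=w+O(e^{-\frac s5})\qquad\text{and}\qquad\partial_s\tilde w=\cA\tilde w-\tfrac12\tilde w+\tilde w^3+O(e^{-\frac s5}),
\end{equation}
uniformly in $x$ and $y$.

\begin{lemma}[ODE behavior]\label{flat}
\begin{enumerate}
\item[(i)] For any points $x_n$ and times $s_n\to\infty$, a subsequence of $w_{x_n}(y,s_n+s)$ converges locally uniformly to one of the functions in Theorem \ref{liouville}.
\item[(ii)] For each $c<\kappa$ there is $s_c$ with the following property. For each $\varepsilon>0$ there is $L$ such that $|w_x(0,s)|\le c$ and $s\ge s_c$ imply $|w_x(0,s')|\le\varepsilon$ for all $s'\ge s+L$.
\item[(iii)] If $a$ is a blowup point, then $w_a(s)\to\iota\kappa$ locally uniformly for some $\iota\in\{\pm1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{typeI}, \eqref{tilde}, interior parabolic estimates, and Theorem \ref{liouville}. It shows that, on $[s,s+1]$ and uniformly in $x$, the function $w_x(0,\cdot)$ is within $o(1)$ of a solution of $y'=-y/2+y^3$ with $|y|\le\kappa$. Hence, there is $\theta<1$ such that $|w_x(0,s+1)|\le\theta|w_x(0,s)|+o(1)$ whenever $|w_x(0,s)|\le c$. Iterating this gives (ii).

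For (iii), it suffices by (i) to show that $\liminf_{s\to\infty}|w_a(0,s)|\ge\kappa$. Suppose not. By continuity and (ii), we have $w_x(0,s)\to0$ uniformly for $x$ near $a$. On a smaller neighborhood, it follows that $\omega(s):=\sup_{[s,s+1]}\|w_x^2\|_4\to0$ uniformly in $x$. All estimates below are uniform on this neighborhood.

By \eqref{approxN}, $z:=e^{3s/2}w_x$ satisfies $\partial_sz=\cL z+w_x^2z$ with error $\lesssim e^{-s/5}\|z(s)\|_{[m]}+e^{3s/10}$. Let $m$ be as in Lemma \ref{step} and let $n(s):=\|z(s)\|_2+\eta\|z(s)\|_{[m]}$ for a small $\eta>0$. By \eqref{step2} and \eqref{step3},
\[
n(s+1)\le(e+C\eta)\,n(s)+Ce^{\frac{3s}{10}}\qquad\text{for large }s .
\]
Thus, $\|z(s)\|_{[m]}\lesssim e^{11s/10}$ and $\omega(s)\lesssim e^{-4s/5}$. Now \eqref{step3} improves to $\|z(s+1)\|_2\le e\|z(s)\|_2+Ce^{9s/10}$, so $\|z(s)\|_2\lesssim e^s$. By \eqref{step1} and \eqref{step2}, also $\|z(s)\|_{[m]}\lesssim e^s$. Since $u(T-e^{-s},x)=e^{-s}z(0,s)$, the point $a$ is not a blowup point.
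\end{proof}

\subsection{The neutral modes}
In this subsection and the next, we take $\iota=1$. The other case follows by changing the sign of $w$. If $q=\tilde w_x-\kappa$, then \eqref{tilde} reads
\begin{equation}\label{qeq}
\partial_sq=\cL q+3\kappa q^2+q^3+O(e^{-\frac s5}).
\end{equation}
Since $q$ is bounded, the comparison principle gives $|q(s)|\lesssim e^{2\cA}|q(s-2)|+e^{-s/5}$. By Nelson's estimate,
\begin{equation}\label{delay}
\|q(s)\|_8\lesssim\|q(s-2)\|_2+e^{-\frac s5}.
\end{equation}

\begin{lemma}[Rank of a blowup point]\label{rank}
Let $a$ be a blowup point. There are $k\in\{0,\dots,d\}$ and orthogonal projections $\Pi(s)$ on $\R^d$ of rank $k$ such that
\[
\|w_a(s)-\kappa\|_8\lesssim s^{-1}\qquad\text{and}\qquad\Big\|s(w_a(s)-\kappa)+\frac\kappa{12}p_{\Pi(s)}\Big\|_2\to0 .
\]
We call $k$ the rank of $a$.
\end{lemma}

\begin{proof}
Let $q=\tilde w_a-\kappa$, so that $\|q(s)\|_2\to0$. For a fixed large $s_1$, we define the envelope
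\[
\fe(s):=\sup_{\sigma\ge s_1}e^{-|s-\sigma|/15}\big(\|q(\sigma)\|_2+e^{-\sigma/15}\big).
\]
It tends to zero and satisfies $\fe(\sigma)\le e^{|s-\sigma|/15}\fe(s)$ and $e^{-s/5}\le\fe(s)^3$. By \eqref{delay}, $\|q\|_8\lesssim\fe$. Hence, the last three terms in \eqref{qeq} are $O(\fe^2)$ in $L^2(\rho\dd y)$.

Let $-\frac\kappa{12}p_{A(s)}$ be the projection of $q(s)$ onto the kernel of $\cL$. We integrate the unstable modes backward from infinity and the stable modes forward. Since the spectral gap $1/2$ exceeds $2/15$, we obtain
\begin{equation}\label{slaved}
\Big\|q+\frac\kappa{12}p_A\Big\|_2\lesssim\fe^2 .
\end{equation}
Projecting \eqref{qeq} onto the kernel and using $3\kappa\cdot8(\kappa/12)^2=\kappa/12$, we find that $A'=-A^2+O(\fe^3)$.

We claim that $\fe(s)\lesssim|A(s)|+e^{-s/15}$. Choose $s_2$ such that $\fe\le\eta$ on $[s_2,\infty)$. For $s,\sigma\ge s_2$, \eqref{slaved} and $|A'|\lesssim\eta\fe$ give
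\[
\|q(\sigma)\|_2\le C|A(s)|+C\eta\,e^{|s-\sigma|/15}\fe(s).
\]
The times $\sigma\le s_2$ contribute $O(e^{-s/15})$ to $\fe(s)$. The claim follows for small $\eta$.

The ordered eigenvalues $\alpha_1\le\dots\le\alpha_d$ of $A$ are locally Lipschitz. By Weyl's inequality, they satisfy
\begin{equation}\label{eigen}
\alpha_i'=-\alpha_i^2+O\big(|A|^3+e^{-\frac s5}\big)\qquad\text{almost everywhere.}
\end{equation}
Let $\alpha_+:=\max(\alpha_d,0)$ and $\alpha_-:=\max(-\alpha_1,0)$. Suppose that $\alpha_->\max(\alpha_+,s^{-2})$ at some large time. As long as this holds, we have $\alpha_-'\ge\alpha_-^2/2$ and $\alpha_+'\le\alpha_-^2/4$. So it holds forever and $\alpha_-$ increases, which contradicts $A\to0$. Therefore, $|A|\lesssim\beta:=\max(\alpha_+,s^{-2})$ for large $s$. By \eqref{eigen}, $\beta'\le-\beta^2/2$, and thus $|A|+\fe\lesssim1/s$.

The bounded functions $\beta_i:=s\alpha_i$ now satisfy $s\beta_i'=\beta_i-\beta_i^2+O(1/s)$. At large times, $\beta_i$ can cross a level other than $0$ and $1$ in only one direction. Hence, it converges, and the limit is $0$ or $1$. It follows that $sA(s)=\Pi(s)+o(1)$ for projections of constant rank. We conclude with \eqref{slaved} and \eqref{tilde}.
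\end{proof}

\subsection{The profile}\label{sec:profile}

\begin{lemma}[Profile]\label{lem:profile}
Assume that $a$ is the only blowup point and that it has rank $d$. Then, as $s\to\infty$,
\[
\sup_{x\in\T^d}\Big|w_x(0,s)-\kappa\Big(1+\frac{e^s\dist(x,a)^2}{6s}\Big)^{-\frac12}\Big|\to0 .
\]
\end{lemma}

\begin{proof}
We argue along sequences $x_n$ and $s_n\to\infty$, and we pass to subsequences freely. If $\dist(x_n,a)\gtrsim1$, both terms tend to $0$. If $\dist(x_n,a)\le e^{-s_n/2}$, both tend to $\kappa$. We may thus assume that $\sigma_n:=-2\log\dist(x_n,a)$ satisfies $\sigma_n\le s_n$ and $\sigma_n\to\infty$. We may also assume that $\varrho_n:=s_n-\sigma_n-\log\sigma_n$ has a limit $\varrho_\infty\in[-\infty,\infty]$. The quantity $e^{s_n}\dist(x_n,a)^2/s_n=e^{\varrho_n}\sigma_n/s_n$ then tends to $e^{\varrho_\infty}$. It remains to prove that
\[
w_{x_n}(0,s_n)\to\Upsilon(\varrho_\infty),\qquad\text{where }\Upsilon(\varrho):=\kappa(1+e^\varrho/6)^{-\frac12}.
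\]

Let $q_n:=\tilde w_{x_n}-\kappa$ and $M_n(s):=e^{s-\sigma_n}/\sigma_n$. For $s\le\sigma_n$, the function $w_{x_n}(s)$ is a translate of $w_a(s)$ by a vector of length $e^{(s-\sigma_n)/2}\le1$. By Lemma \ref{rank} and \eqref{affine}, we have $\|q_n(s)\|_2\lesssim1/\sigma_n$ on $[\sigma_n-2,\sigma_n]$. Since $\int(|y+y_0|^2-2d)\rho\dd y=|y_0|^2$, we also have
\[
\sigma_n\int q_n(\sigma_n)\rho\dd y\to-\frac\kappa{12}.
\]
As long as $\|q_n\|_2\le C_1M_n$, \eqref{delay} bounds the last three terms in \eqref{qeq} by $CC_1^2M_n^2$. Duhamel's formula and a continuity argument therefore give $\eta_0>0$ such that
\begin{equation}\label{exit}
\Big\|q_n(s)+\frac\kappa{12}M_n(s)\Big\|_2\lesssim M_n(s)^2+\big(e^{-\frac{s-\sigma_n}2}+o(1)\big)M_n(s)
\end{equation}
whenever $s\ge\sigma_n$ and $M_n(s)\le\eta_0$.

If $\varrho_\infty=-\infty$, then $\|q_n(s_n)\|_2\to0$, and we conclude with Lemma \ref{flat}(i). Otherwise, consider a limit of $w_{x_n}(y,\sigma_n+\log\sigma_n+\varrho)$ as in Lemma \ref{flat}(i). By \eqref{exit}, it equals $\kappa-\kappa e^\varrho/12+O(e^{2\varrho})$ as $\varrho\to-\infty$, so it is $\Upsilon(\varrho)$. This settles the case of finite $\varrho_\infty$. The case $\varrho_\infty=\infty$ follows from $\Upsilon(0)<\kappa$ and Lemma \ref{flat}(ii).
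\end{proof}

\subsection{On the number and rank of the blowup points}

\begin{proposition}\label{generic}
For almost every $g$, either $T(g)=\infty$, or \eqref{typeI} holds and there is exactly one blowup point, which has rank $d$.
\end{proposition}

The proof rests on a count. Near a point of rank $k$, the flow expands the volume of the $d+1$ unstable modes by about $e^{(1+d/2)s}s^{-k}$, while these modes must stay in a ball of radius $O(1/s)$. At this resolution, there are about $se^{(1+d/2)s}$ possible positions of $(a,T)$. The admissible parameters thus have measure about $s^{k-d}$, which tends to zero unless $k=d$.

\begin{proof}
Let $\varepsilon:=1/10$. We call a frame $(b,T')$ \emph{$\sigma$-close} to $(a,T)$ if
\[
\dist(b,a)\le e^{-\frac\sigma2}\sigma^{-\varepsilon}\qquad\text{and}\qquad|T'-T|\le e^{-\sigma}\sigma^{-1-\varepsilon}.
\]
We treat a point of rank less than $d$ (the case $\ell=1$) and two distinct points (the case $\ell=2$) together. Let $n:=\ell(d+1)$. We work with $\ell$-tuples of functions. For these, $\|\cdot\|_2$ is the Hilbert direct sum norm, $\|\cdot\|_{[m]}$ is the maximum over the components, and $P$ acts componentwise. Let $\mathbf h_1,\dots,\mathbf h_n$ be the standard orthonormal basis of the range of $P$.

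\smallskip
\emph{Step 1: The exceptional sets.} Let $K\in\mathbb N$. The constants $m\ge2$, $\vartheta_0>0$, and $s_*$ depend only on $K$ and the coefficients, and they are chosen in Step 3. Fix an integer $s_0\ge s_*$, signs $\iota_1,\dots,\iota_\ell$, and distinct elementary forcings, which we relabel as $\psi_1,\dots,\psi_n$. Let $\Gamma$ be the set of all $g\in\cG$ for which there are $T\in[1/K,K]$ and $a_1,\dots,a_\ell\in\T^d$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\|g\|_\infty\le K$, the solution exists on $(0,T)$, and $t(T-t)^{1/2}\|u(t)\|_\infty\le K$ there.
\item[(b)] For all $\sigma\ge s_0$, all $j$, and all frames $(b,T')$ which are $\sigma$-close to $(a_j,T)$, the function $w=w_{b,T'}(\sigma)$ satisfies $\|w-\iota_j\kappa\|_4\le K/\sigma$. If $\ell=1$, it also satisfies
\[
\sigma\tr\big(P(3w^2-\tfrac32)P\big)\ge-(d-1)-\varepsilon .
\]
\item[(c)] The $\psi_i$ vanish for $t>T-e^{-s_0}$. The derivative $z_i$ of $(w_{a_j,T}(s_0))_{j\le\ell}$ with respect to $g$ in the direction $\psi_i$ satisfies $\|z_i-\mathbf h_i\|_{[m]}\le\vartheta_0$.
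\end{enumerate}
There are countably many such sets. The bound in (a) prevents a limit of solutions from blowing up before $T$. Hence, the set of all $(g,T,a)$ satisfying (a)--(c) is closed, and so is $\Gamma$.

\smallskip
\emph{Step 2: The exceptional sets contain all bad $g$.} Assume that \eqref{typeI} holds and that there is a blowup point $a_1$ of rank $k<d$, or that there are two blowup points $a_1\ne a_2$. Condition (a) holds for large $K$.

For a frame which is $\sigma$-close to $(a_j,T)$, we set $\theta:=1+(T-T')e^\sigma=1+O(\sigma^{-1-\varepsilon})$. Then
\[
w_{b,T'}(y,\sigma)=\theta^{-\frac12}\,w_{a_j}\big(\theta^{-\frac12}(y+y_0),\,\sigma-\log\theta\big),\qquad|y_0|\le\sigma^{-\varepsilon}.
\]
By Lemma \ref{rank} and \eqref{affine}, the function $\sigma(\iota_jw_{b,T'}(\sigma)-\kappa)+\frac\kappa{12}p_{\Pi(\sigma-\log\theta)}$ is bounded in $L^4(\rho\dd y)$ and tends to zero in $L^1(\rho\dd y)$, uniformly in the frame. It thus tends to zero in $L^2(\rho\dd y)$. Since $6\kappa\cdot\kappa/12=1/4$, \eqref{trace} shows that $\sigma\tr(P(3w^2-\frac32)P)\to-k$. So (b) holds for large $K$ and all sufficiently large $s_0$.

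We now fix $K$ and turn to (c). Let $t_1:=T-e^{-s_0}$. Let $\chi$ be a fixed cutoff near the origin whose support is small compared with the torus and with $\dist(a_1,a_2)$. For $\mathbf h\in\{1,y_1/\sqrt2,\dots,y_d/\sqrt2\}$, consider the function
\[
e^{\frac{s_0}2}\chi(x-a_j)\,\mathbf h\big(e^{\frac{s_0}2}(x-a_j)\big)\qquad\text{on }\T^d .
\]
In similarity coordinates at time $s_0$, it is $\mathbf h$ in the frame $(a_j,T)$ and $0$ in the other frame. The error is $O(e^{(1-m)s_0/2})$ in $\|\cdot\|_{[m]}$. We fix $s_0$ so large that this error is at most $\vartheta_0/2$.

It remains to approximate a given continuous function uniformly by the derivative of $u(t_1)$ along an elementary forcing supported before $t_1$. Take $\psi=|I|^{-1}1_I\eta$, where $I\subset[t_1-2|I|,t_1]$. By \eqref{product} and \eqref{heat}, the derivative of $v(t_1)$ in this direction equals $\int e^{(t_1-t)\Delta}(h^{-1}\psi)(t)\dd t+O(|I|^{1/10})$. Hence, the derivative of $u(t_1)$ tends to $\eta$ uniformly as $|I|\to0$. The rational trigonometric polynomials are dense, so (c) can be arranged.

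\smallskip
\emph{Step 3: An invariant cone and a Jacobian estimate.} Let $s>s_0$ be an integer. Let $(b_j,T')_{j\le\ell}$ be frames which are $s$-close to $(a_j,T)$, with $T'\ge T$. They are also $\sigma$-close for all $\sigma\in[s_0,s]$. For large $s_*$, condition (a) gives $|w_{b_j,T'}|\le3K^2$ on $[s_0,s]$.

Let $z$ be the $\ell$-tuple formed by the difference of two such solutions, written in the same frames, whose forcings differ by a combination of the $\psi_i$. Alternatively, let $z$ be the derivative of one such solution along a combination of the $\psi_i$. The $\psi_i$ vanish after $T'-e^{-s_0}$. Thus, \eqref{approxL} holds on $[s_0,s]$, and (b) gives $|V|\lesssim1$ and $\|V(\sigma)\|_4\lesssim1/\sigma$. Let $m$ and $C$ be as in Lemma \ref{step}. For $\Lambda\ge2C$ and $0<\vartheta\le1$, we define
\[
\cK:=\big\{z\colon\|z\|_{[m]}\le\Lambda\|z\|_2\ \text{ and }\ \|(1-P)z\|_2\le\vartheta\|Pz\|_2\big\}.
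\]
We fix $\Lambda$ so large that the unit sphere of the range of $P$ lies in the interior of $\cK$.

Assume that $z(\sigma)\in\cK$. By \eqref{step3}, we have $z(\sigma+1)=e^{\cL}z(\sigma)+O(\sigma^{-1}\|Pz(\sigma)\|_2)$ in $L^2(\rho\dd y)$. The operator $e^{\cL}$ expands the range of $P$ by at least $e^{1/2}$, and it has norm one on the kernel of $P$. If $s_*$ is large depending on $\Lambda$ and $\vartheta$, it follows that
\[
\|Pz(\sigma+1)\|_2\ge\tfrac32\|Pz(\sigma)\|_2\ge\|z(\sigma)\|_2\qquad\text{and}\qquad\|(1-P)z(\sigma+1)\|_2\le\tfrac32\vartheta\|Pz(\sigma)\|_2 .
\]
By \eqref{step2}, also $\|z(\sigma+1)\|_{[m]}\le\Lambda\|z(\sigma)\|_2$. We conclude that
\begin{equation}\label{cone}
z(s_0)\in\cK\setminus\{0\}\quad\Longrightarrow\quad z(\sigma)\in\cK\ \text{ and }\ Pz(\sigma)\ne0\quad\text{for all integers }\sigma\in[s_0,s].
\end{equation}

Now let $z_1,\dots,z_n$ be the derivatives along $\psi_1,\dots,\psi_n$, and assume that $\|z_i(s_0)-\mathbf h_i\|_{[m]}\le2\vartheta_0$. We choose $\vartheta_0$ so small, depending on $\vartheta$, that this has two consequences. First, every linear combination of the $z_i(s_0)$ lies in $\cK$. Second, the matrix $W(\sigma)$ with columns $Pz_i(\sigma)$ satisfies $|\det W(s_0)|\ge1/2$. We insert \eqref{step3} into the Duhamel formula and use $\|P(Vf)\|_2\lesssim\|V\|_4\|f\|_2$ and \eqref{cone}. This gives
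\[
W(\sigma+1)=e^{\cL}\Big(1+\int_0^1e^{-r\cL}PV(\sigma+r)Pe^{r\cL}\dd r+O\big(\vartheta\sigma^{-1}+\sigma^{-2}\big)\Big)W(\sigma),
\]
where all operators act on the range of $P$ and the implicit constant does not depend on $\vartheta$. Therefore,
\[
\log\frac{|\det W(\sigma+1)|}{|\det W(\sigma)|}=\ell\Big(1+\frac d2\Big)+\int_\sigma^{\sigma+1}\tr(PVP)\dd\sigma'+O\big(\vartheta\sigma^{-1}+\sigma^{-2}\big).
\]
We fix $\vartheta$ so that the term $O(\vartheta/\sigma)$ is at most $\varepsilon/\sigma$. This determines $\vartheta_0$ and $s_*$. Summing in $\sigma$ and using (b), we obtain
\begin{equation}\label{jacobian}
|\det W(s)|\gtrsim
\begin{cases}
e^{(1+\frac d2)s}\,s^{-(d-1)-2\varepsilon}&\text{if }\ell=1,\\
e^{(2+d)s}\,s^{-C}&\text{if }\ell=2.
\end{cases}
\end{equation}

\smallskip
\emph{Step 4: The slices are null.} Fix $g\in\cG$ and a compact set $O\subset\R^n$. Let $\Sigma$ be the compact set of all $(\lambda,T,a)$ with $\lambda\in O$ for which $g+\sum_i\lambda_i\psi_i$ satisfies (a)--(c). The derivatives in (c) are defined near $\Sigma$, and they are continuous in $(\lambda,T,a)$ with respect to $\|\cdot\|_{[m]}$. Hence, there is $r>0$ such that the bound in (c) holds with $2\vartheta_0$ within distance $2r$ of $\Sigma$. Let $E$ be the intersection of the $\lambda$-projection of $\Sigma$ with a closed ball of diameter $r$. By Lemma \ref{slices}, it suffices to show that $|E|=0$.

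For a large integer $s$, we cover $(\T^d)^\ell\times[1/K,K]$ by
\[
O\Big(\big(e^{\frac s2}s^\varepsilon\big)^{\ell d}\,e^ss^{1+\varepsilon}\Big)
\]
closed cells. Each cell is a product of cubes of diameter at most $e^{-s/2}s^{-\varepsilon}$ and an interval of length at most $e^{-s}s^{-1-\varepsilon}$. For a given cell, let $b_j$ be the centers of the cubes and let $T'$ be the right endpoint of the interval. Let $E'$ be the compact set of all $\lambda\in E$ such that $(\lambda,T,a)\in\Sigma$ for some $(a,T)$ in the cell. The map
\[
F(\lambda):=P\big(w_{b_j,T'}(s)\big)_{j\le\ell}\in\R^n
\]
is $C^1$ near $E'$, and its Jacobian on $E'$ satisfies \eqref{jacobian}.

Let $\lambda\ne\lambda'$ belong to $E'$. The segment between them, paired with $(T',b)$, stays within $2r$ of $\Sigma$. Integrating the derivatives along this segment shows that the difference of the two solutions at time $s_0$ lies in $\cK\setminus\{0\}$. By \eqref{cone}, $F$ is injective on $E'$. By (b), $F(E')$ lies in a ball of radius $O(1/s)$. The area formula now yields
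\[
|E'|\cdot\min_{E'}|\det DF|\lesssim s^{-n}.
\]
We sum over the cells. If $\ell=1$, we obtain
\[
|E|\lesssim s^{\varepsilon d+1+\varepsilon}\cdot s^{d-1+2\varepsilon}\cdot s^{-d-1}=s^{-1+(d+3)\varepsilon}\le s^{-\frac25}.
\]
If $\ell=2$, we obtain $|E|\lesssim e^{-s}s^C$. Letting $s\to\infty$ gives $|E|=0$. Thus, every set $\Gamma$ is $\nu$-null. Together with Step 2 and Proposition \ref{rate}(ii), this completes the proof.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
We call a pair $(\xi,g)$ good if $T(g)=\infty$, or if (i) and (ii) of the theorem hold with $u$ in place of $\phi-X$ and $T(g)$ in place of $T$. This is a measurable condition, since $a$ must be the limit of the maximum points of $|u(t)|$.

For almost every $\xi$, Proposition \ref{transform} provides admissible coefficients. By Proposition \ref{generic} and Lemma \ref{lem:profile}, the pair $(\xi,g)$ is then good for almost every $g$. By Fubini's theorem, there is a deterministic $g\in\cG$ such that $(\xi,g)$ is good almost surely.

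By \eqref{shift}, $\phi^g$ is the solution of \eqref{spde} with noise $\xi+g$. The linear evolution of this noise is $X+\cI g$, and
\[
\phi^g-(X+\cI g)=u+(R-X-\cI g).
\]
The last term is bounded on compact time intervals, so it affects neither (i) nor (ii). Hence, the solution with noise $\xi+g$ is almost surely either global or satisfies (i) and (ii). Since the laws of $\xi+g$ and $\xi$ are equivalent, the same is true for $\phi$. Proposition \ref{rate}(i) excludes the first alternative.
\end{proof}

\end{document}
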